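\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\aaaa}{{\mathbb A}}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Ss}{{\mathcal S}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\length}{length}

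\title{Direct Images of Semistable Parabolic Higgs Bundles\\ in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that semistable parabolic Higgs bundles with vanishing Chern classes are preserved by higher direct images under projective log smooth morphisms. The direct images are taken with either the logarithmic or the algebraic $L^2$ Dolbeault complex. The dimensions, the parabolic weights and the residues are arbitrary, and no harmonic metric is needed. In characteristic $p$ the theorem holds for morphisms that lift modulo $p^2$, provided that the rank $r$ and the relative dimension $d$ satisfy $r+d\le p$. In that range direct images also commute with the inverse Cartier transform. The bound is optimal for every prime $p$ and all $r,d\ge 1$.
\end{abstract}

\tableofcontents

\section{Introduction}

Non abelian Hodge theory singles out a class of Higgs bundles on a smooth projective variety $X$: those which are semistable and have vanishing Chern classes. Over $\cc$ the polystable ones correspond to semisimple local systems \cite{Si1}. In the presence of a normal crossings divisor $D$ one uses parabolic Higgs bundles, and their relation with tame harmonic bundles is due to Simpson \cite{Si2} for curves and to Mochizuki \cite{Mo1} in general. In characteristic $p$, when $(X,D)$ lifts modulo $p^2$, one passes from Higgs bundles to connections by the inverse Cartier transform $C^{-1}$ of Ogus and Vologodsky \cite{OV}, whose logarithmic form is due to Schepler \cite{Sc}.

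We are concerned with the behavior of this class under a morphism $f:(X,D)\to(Y,Q)$. Donagi, Pantev and Simpson \cite[Theorem 3.6]{DPS} take a semistable family of complex curves, and the parabolic Higgs bundle of a tame harmonic bundle with nilpotent residues. They write down an algebraic $L^2$ Dolbeault complex. Its higher direct images $F^i_a$, indexed by parabolic levels $a$, are shown to be locally free, to commute with base change, and to form the parabolic Higgs bundle of the direct image harmonic bundle. Multiple fibers and ramified horizontal divisors are added in \cite[Section 12]{DPS2}. For $Y$ a point, the $L^2$ theory in any dimension is due to Mochizuki \cite{Mo3}. Local freeness is obtained in \cite{DPS} from the decomposition theorem for twistor $\mathcal D$-modules, and the authors note in their Section 7.2 that they have no direct proof of it.

Our main result, Theorem \ref{main}, is an algebraic theorem over an arbitrary algebraically closed field. Let $f$ be any log smooth morphism of projective pairs, of relative dimension $d$, and let $E$ be any semistable parabolic Higgs bundle of rank $r$ with vanishing Chern classes. Then the $F^i_a$ are locally free, commute with base change, and form a semistable parabolic Higgs bundle with vanishing Chern classes. The horizontal components of $D$ may cross, $f$ need not be flat, and the residues need not be nilpotent. In characteristic zero there is no further hypothesis. In characteristic $p$ we assume that $f$ lifts modulo $p^2$ and that
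\[
\boxed{\;r+d\le p,\;}
\]
and we also prove compatibility with the non abelian Hodge correspondence: for nilpotent $E$,
\[
C^{-1}F^i(E)\cong F^i(C^{-1}E).
\]
The inequality cannot be weakened. Theorem \ref{sharp} gives a counterexample to the main theorem for every $p$ and all $r,d\ge1$ with $r+d>p$.

The statements in \cite{DPS} about local systems and harmonic metrics are transcendental, and we do not generalize the one about metrics. We show in Section \ref{sec-analytic} that, given our theorem, the comparison with local systems only has to be made over $Y-Q$.

Several special cases in characteristic $p$ are known. Illusie \cite{Il} proved local freeness for semistable families with constant coefficients, and Langer \cite[Section 4]{La3} studied the semistability of the resulting bundles. Direct images of Fontaine modules were treated by Faltings \cite{Fa} and by Ogus and Vologodsky \cite{OV}, who also showed that the Cartier transform commutes with smooth proper direct images in a range of degrees. The closest work on the $L^2$ complex is that of Sheng and Zhang \cite{SZ}. They prove a Cartier comparison theorem for intersection complexes, and degeneration theorems when the coefficients are \emph{periodic} under the Higgs--de Rham flow of Lan, Sheng and Zuo \cite{LSZ2}. A semistable bundle over $\Fbar$ is in general only \emph{eventually} periodic, and they point out that their argument does not reach that case.

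The proof uses these flows, which alternate $C^{-1}$ with passage to an associated graded. Arapura \cite{Ar} used them in a similar spirit to prove vanishing theorems. One obstacle is that the $L^2$ complex does not commute with passage to the graded, because the rank of a residue can drop. We therefore use a larger family of complexes, defined by \emph{boundary conditions}, and let the boundary condition move with the flow. In the periodic range, Frobenius multiplies any defect of local freeness by a power of $p$, so there is none. We then go backwards to the beginning of the flow. This last step is global on $Y$: the differentials of the relevant spectral sequence are maps between semistable Higgs bundles of degree zero, and this forces them to have constant rank.

Section \ref{sec-prelim} fixes notation, and Section \ref{sec-setup} defines the complexes and states the theorem. Section \ref{sec-comp} compares direct images with the two operations that make up a flow. Section \ref{sec-flows} constructs flows of parabolic bundles, and Section \ref{sec-proof} finishes the proof. The counterexamples and the complex analytic case are in Section \ref{sec-further}.

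\section{Preliminaries}\label{sec-prelim}

\subsection{The geometric setting}

Let $k$ be an algebraically closed field. A \emph{pair} $(X,D)$ is a smooth connected projective variety, of dimension $n$, with a simple normal crossings divisor $D=\sum_{i\in I}D_i$. All forms and vector fields are logarithmic, so $\Omega^q_X$ stands for $\Omega^q_X(\log D)$.

A morphism of pairs $f:(X,D)\to(Y,Q)$ is a morphism with $f^{-1}(Q)\subset D$ as sets. Write $f^*Q_j=\sum_i m_{ij}D_i$ and $m=\dim Y$. We call $f$ \emph{log smooth} if $f^*\Omega^1_Y$ is a subbundle of $\Omega^1_X$. The quotient $\Omega^1_{X/Y}$ then has rank $d=n-m$. The components of $D$ not contained in $f^{-1}(Q)$ are called \emph{horizontal}. Semistable families with a relative normal crossings horizontal divisor are log smooth, and so are blow-ups of strata.

A \emph{frame} on an open set is a list $t_1,\dots,t_n$ of rational functions, invertible off $D$, such that the $\dlog t_i$ are a basis of $\Omega^1_X$. The dual vector fields $\partial_i$ commute, and in characteristic $p$ they satisfy $\partial_i^p=\partial_i$. A frame is \emph{adapted} to a log smooth $f$ if $t_1,\dots,t_m$ is the pullback of a frame on $Y$, and each horizontal component meeting the open set is defined by one of the $t_i$, the others having order zero along it. Adapted frames exist Zariski locally. When using one, we give a horizontal component the same index as its equation.

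In characteristic $p$, a \emph{lifting} of a pair is a smooth lifting $\widetilde X$ to $W_2(k)$ with smooth liftings $\widetilde D_i\subset\widetilde X$. A lifting of $f$ is a lifting $\tilde f$ between lifted pairs such that $\tilde f^*\widetilde Q_j=\sum m_{ij}\widetilde D_i$.

\subsection{Parabolic sheaves and $\lambda$-connections}

Consider the graded sheaf of rings
\[
\Ss=\bigoplus_{b\in\rr^I}\Oo_X\Big(\sum_i\lfloor b_i\rfloor D_i\Big).
\]
A graded $\Ss$-module $E$ is a family of sheaves $E_b$, with maps $E_b\to E_{b'}$ for $b\le b'$, such that adding $1$ to $b_i$ twists by $D_i$. We call $E$ a \emph{parabolic sheaf} if the $E_b$ are coherent, are constant on the cells of a locally finite hyperplane arrangement, and are right continuous: $E_{b+\epsilon}=E_b$ for small $\epsilon\ge0$. Torsion freeness, reflexivity and saturation are meant level by level.

A \emph{parabolic bundle} is a locally free graded $\Ss$-module of finite rank. These are the locally abelian parabolic bundles of \cite{DPS}. Their \emph{weights} are the values of the $b_i$ at which $E_b$ jumps. A \emph{subbundle} is a subsheaf that is locally a direct summand. A map has \emph{constant rank} if its kernel and image are subbundles. Pullback by a morphism of pairs is extension of scalars.

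When the weights lie in $\frac1N\zz$, a parabolic sheaf is locally a graded module on the regular scheme obtained by adjoining $N$-th roots of the equations of the $D_i$. This holds even if $p$ divides $N$. Fibers of bundles and zeros of maps are taken on this cover.

\begin{lemma}[cf.\ \cite{Bo}]\label{levelwise}
A parabolic sheaf all of whose levels are locally free is a parabolic bundle.
\end{lemma}
\begin{proof}
Each $E_b$ is determined by its stalks in codimension one, and at the generic point of $D_i$ it depends only on $b_i$. So the jumps occur along hyperplanes $b_i=\mathrm{const}$. After relabeling them we may suppose that the weights lie in $\frac1N\zz$. The corresponding module on the regular cover is free over $\Oo_X$. It is therefore maximal Cohen--Macaulay, hence free, and Nakayama's lemma gives a homogeneous basis.
\end{proof}

In particular, a reflexive parabolic sheaf is a bundle outside codimension three. We use the parabolic Chern character in the form given by Iyer and Simpson \cite{IS}:
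\begin{equation}\label{ch}
\ch(E)=\int_{[0,1)^I}e^{-\sum b_iD_i}\ch(E_b)\,db\ \Big/\int_{[0,1)^I}e^{-\sum b_iD_i}\,db .
\end{equation}
It is additive in exact sequences. For a bundle, $\ch_j$ is a rational polynomial of degree at most $j$ in the weights. If these lie in $\frac1N\zz$ with $N$ invertible in $k$, it is the Chern character of the corresponding bundle on the root stack. Given an ample class $H$, put $\deg E=c_1(E)H^{n-1}$.

Let $\lambda\in\{0,1\}$. A \emph{$\lambda$-connection} on $E$ is an integrable operator $\nabla:E_b\to E_b\otimes\Omega^1_X$ with $\nabla(ge)=g\nabla e+\lambda e\otimes dg$ for $g\in\Ss$. Its components in a frame are denoted $\nabla_i$. For $\lambda=0$ it is a Higgs field, written $\theta$. We say that $\theta$ has \emph{level $\le\ell$} if all products of $\ell+1$ of its components vanish. A subsheaf is \emph{invariant} if the $\nabla_i$ preserve it. A torsion free $E$ of degree zero is \emph{semistable} if all invariant subsheaves have degree $\le0$.

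A finite decreasing filtration of $E$ is \emph{transverse} if $\nabla\Fil^q\subset\Fil^{q-1}\otimes\Omega^1_X$. Then $\gr E$ is a Higgs sheaf, whose field lowers the grading by one.

\subsection{The inverse Cartier transform}\label{sec-cartier}

Let $k$ have characteristic $p$. The absolute Frobenius $\Fr$ maps $\Ss_b$ to $\Ss_{pb}$, and its image is the kernel of $d$. Decomposing $\Ss$ into eigenspaces for the $\partial_i$ of a frame gives
\begin{equation}\label{frob}
(\Fr^*E)_b=\bigoplus_{e\in\{0,\dots,p-1\}^n}t^e\otimes E_{(b+\dv t^e)/p}.
\end{equation}
Thus $\Fr^*$ is exact and preserves reflexivity, and $\Fr^*E$ is a bundle if and only if $E$ is. For a bundle, $\ch_j(\Fr^*E)=p^j\ch_j(E)$. This is clear on a root stack of order prime to $p$, and follows in general by continuity in the weights.

Let $\eta\in X$ be a point of codimension $c\ge1$, and suppose that all $E_b$ are locally free on the punctured spectrum of $\Oo_\eta$. For $j<c$ the local cohomology modules $H^j_\eta(E_b)$ have finite length. Put
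\[
\delta_j(E)=\int_{[0,1)^I}\length H^j_\eta(E_b)\,db .
\]

\begin{lemma}\label{length}
We have $\delta_j(\Fr^*E)=p^c\delta_j(E)$. If $\delta_j(E)=0$ then $H^j_\eta(E_b)=0$ for every $b$. If this holds for all $j<c$, then every $E_b$ is free at $\eta$.
\end{lemma}
\begin{proof}
Use a frame made of units and equations of the components through $\eta$. The right side of \eqref{frob} is $\Fr_*(\Fr^*E)_b$. Summing lengths over $e$ and integrating over $b$ gives $p^n\delta_j(E)$. On the other hand $\Fr_*$ multiplies lengths at $\eta$ by $p^{n-c}$. The second assertion follows from right continuity, and the third from the Auslander--Buchsbaum formula.
\end{proof}

Fix a lifting of $(X,D)$. We recall $C^{-1}$ in the explicit form of \cite{LSZ1}. The local liftings $\phi$ of Frobenius with $\phi^*\widetilde D_i=p\widetilde D_i$ form a torsor under the sheaf of $p$-linear maps $h:\Omega^1_X\to\Oo_X$. Each gives a $p$-linear map $\zeta_\phi=\phi^*/p$ from $\Omega^1_X$ to closed $1$-forms, and
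\begin{equation}\label{zeta}
\zeta_{\phi+h}=\zeta_\phi+d\circ h .
\end{equation}
Let $E$ be a parabolic Higgs sheaf of level $<p$. The connection $C^{-1}E$ is identified with $\Fr^*E$ by each $\phi$. Write $\iota_\phi:E_b\to(C^{-1}E)_{pb}$ for the resulting $p$-linear map. The connection and the gluing are given by
\begin{align}
\nabla\iota_\phi(u)&=\sum_i\iota_\phi(\theta_iu)\,\zeta_\phi(\dlog t_i),\label{conn}\\
\iota_{\phi+h}(u)&=\sum_{|\gamma|<p}\frac{h^\gamma}{\gamma!}\,\iota_\phi(\theta^\gamma u),\qquad h_i=h(\dlog t_i).\label{glue}
\end{align}
The functor $C^{-1}$ commutes with pullback by a lifted morphism of pairs $\tilde g$. The isomorphism is again given by \eqref{glue}, with $h$ the difference between $\tilde g\phi'$ and $\phi\tilde g$; compare \cite[Appendix]{La3}.

Lift a frame to products $\tilde t_i$ of units and powers of equations of the $\widetilde D_j$. There is then a \emph{standard} lifting $\phi$, with $\phi^*\tilde t_i=\tilde t_i^{\,p}$. It satisfies $\zeta_\phi(\dlog t_i)=\dlog t_i$. In the corresponding trivialization,
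\begin{equation}\label{eigen}
\nabla_i\ \text{ acts on the summand $e$ of \eqref{frob} as }\ e_i+\theta_i .
\end{equation}
Moreover $\nabla_i^p=\partial_i\otimes1$. An invariant subspace of the generic fiber of $C^{-1}E$ is therefore stable under both $\partial_i\otimes1$ and $1\otimes\theta_i$. By Cartier descent it comes from an invariant subspace for $E$. Hence $C^{-1}$ preserves semistability.

\section{Setup and statement of results}\label{sec-setup}

\subsection{Local study along the boundary}

Let $E$ be a parabolic bundle with $\lambda$-connection. For $J\subset I$ put $D_J=\bigcap_{j\in J}D_j$, and let $\mathbf 1_J\in\rr^I$ be the indicator vector. For levels $b$ vanishing on $J$ put
\[
(\Gr_JE)_b=E_b\Big/\sum_{j\in J}E_{b-\epsilon\mathbf 1_j}.
\]
This is a parabolic bundle on $D_J$, with respect to the remaining components of $D$. We write $u|_J$ for the class of $u\in E_b$. The vector fields of $X$ act on $\Gr_JE$, so it makes sense to speak of invariant subsheaves. The residues $N_j$, $j\in J$, are endomorphisms of $\Gr_JE$ commuting with this action. Put $N_J=\prod_{j\in J}N_j$.

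From now on $f:(X,D)\to(Y,Q)$ is log smooth.

\begin{definition}
A \emph{boundary condition} for $E$ is a family of invariant subbundles $P_J\subset\Gr_JE$, indexed by the sets $J$ of horizontal components, such that $P_\emptyset=E$ and
\begin{equation}\label{bc}
N_j(\Gr_jP_J)\subset P_{J\cup j}\subset\Gr_jP_J\qquad(j\notin J).
\end{equation}
\end{definition}

The two cases of interest are
\[
P^{\log}_J=\Gr_JE,\qquad P^{L^2}_J=N_J(\Gr_JE).
\]
The second is a boundary condition as soon as all the $N_J$ have constant rank.

\subsection{The Dolbeault complexes}

Let $b$ be a level vanishing on the horizontal components. Define $\Omega^q_X(E,P)_b\subset E_b\otimes\Omega^q_X$ by asking that, for each horizontal $J$, the iterated residue in $(\Gr_JE)_b\otimes\Omega^{q-|J|}_{D_J}$ have coefficients in $P_J$. In an adapted frame,
\begin{equation}\label{terms}
\Omega_X(E,P)_b=\bigoplus_{S\subset\{1,\dots,n\}}L_{S^h}(P)\,\dlog t_S ,
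\end{equation}
where $S^h$ is the set of horizontal indices in $S$ and
\[
L_T(P)=\{u\in E_b:\ u|_J\in P_J\text{ for all }J\subset T\}.
\]
Invariance and the first inclusion in \eqref{bc} show that this is a subcomplex. Let $\Omega_{X/Y}(E,P)_b$ be its image in $E_b\otimes\Omega^\bullet_{X/Y}$. It is given by \eqref{terms} with $S\subset\{m+1,\dots,n\}$.

For $P^{\log}$ we get the full logarithmic complex. For $P^{L^2}$ we get a parabolic form of the intersection complex of Kashiwara and Kawai \cite{KK}, studied algebraically in \cite{SZ}. Its description by residues is attributed there to X.~Lin.

For a level $a$ on $Y$ put $(f^*a)_i=\sum_jm_{ij}a_j$, and define
\[
F^i(E,P)_a={\mathbb R}^if_*\,\Omega_{X/Y}(E,P)_{f^*a}.
\]
These form a parabolic sheaf on $(Y,Q)$. By \eqref{terms}, the filtration of the absolute complex by the number of forms coming from $Y$ has graded pieces $f^*\Omega^q_Y\otimes\Omega_{X/Y}(E,P)[-q]$. The first connecting map is the \emph{Gauss--Manin} $\lambda$-connection on $F^i(E,P)$.

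\begin{remark}\label{rem-dps}
In the situation of \cite{DPS}, $d=1$, the horizontal components are disjoint, and each residue $N$ is nilpotent of constant Jordan type on $V=\Gr_jE$. Their complex is built from the steps $W_0$ and $W_{-2}$ of the weight filtration of $N$. It is a subcomplex of $\Omega_{X/Y}(E,P^{L^2})$, with quotient $N:V/W_0\to N(V)/W_{-2}$. This map is an isomorphism, since $\ker N\subset W_0$ and $NW_0=W_{-2}$. The inclusion extends to the absolute complexes. So $F^i(E,P^{L^2})$ is their direct image, with its Higgs field.
\end{remark}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $f:(X,D)\to(Y,Q)$ be a log smooth morphism of pairs over $k$, of relative dimension $d$. Let $E$ be a parabolic bundle of rank $r$, with real weights, carrying a Higgs field or a connection. Assume that $c_1(E)$ is numerically trivial and that, for some ample $H$, $E$ is semistable with $\ch_2(E)H^{n-2}=0$. If $k$ has characteristic $p>0$, assume that a lifting of $f$ to $W_2(k)$ is given and that $r+d\le p$.

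Then all products of residues have constant rank on the $\Gr_JE$. For $P=P^{\log}$ or $P^{L^2}$, the sheaves $F^i(E)=F^i(E,P)$ have the following properties.
\begin{enumerate}
\item Every $F^i(E)_a$ is locally free, and $F^i(E)$ is a parabolic bundle.
\item The fiber of $F^i(E)_a$ at any $y\in Y$ is the $i$-th hypercohomology of the complex $\Omega_{X/Y}(E,P)_{f^*a}\otimes^{\mathbb L}_{\Oo_Y}k(y)$. If $f$ is flat, this complex is the ordinary restriction to $X_y$.
\item With its Gauss--Manin $\lambda$-connection, $F^i(E)$ is semistable for every polarization of $Y$, and $\ch_jF^i(E)$ is numerically trivial for all $j>0$.
\item Suppose that $p>0$ and that $E$ is a nilpotent Higgs bundle. Then $F^i(E)$ has level $\le r+d-1$, and there is a natural isomorphism of parabolic connections $C^{-1}F^i(E)\cong F^i(C^{-1}E)$.
\end{enumerate}
\end{theorem}

Conditions involving $H^{n-2}$ are understood to be empty when $n\le1$.

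\section{Comparison of complexes}\label{sec-comp}

We show that the direct image of $(E,P)$ is compatible with $\gr$ and with $C^{-1}$. Semistability plays no role in this section.

\subsection{Passing to the associated graded}

\begin{lemma}\label{pieces}
Let $P_J\subset\Gr_JE$ be subbundles with $P_{J\cup j}\subset\Gr_jP_J$; here $P_\emptyset$ need not be all of $E$. Let $L^q\subset L_T(P)$ consist of the sections with $u|_J=0$ for all $J\subset T$ with $|J|>q$. Then $u\mapsto(u|_J)$ induces an isomorphism
\[
L^q/L^{q-1}\cong\bigoplus_{J\subset T,\ |J|=q}(P_J)_{b-\epsilon\mathbf 1_{T-J}} .
\]
\end{lemma}
\begin{proof}
The map is defined because $P_J$ is locally a direct summand, and it is injective by definition. Let $u_J$ be a local section of the summand indexed by $J$. We construct sections $u_K$ of $(P_K)_{b-\epsilon\mathbf 1_{T-J}}$ for $K\subset J$, by descending induction, so that $u_K|_j=u_{K\cup j}$ for $j\in J-K$. The $u_{K\cup j}$ are sections of $\Gr_jP_K$ which agree in the double graded pieces. Such a family lifts locally to $P_K$. Indeed it suffices to check this for a parabolic line bundle, where it says that compatible functions on coordinate hyperplanes extend to the ambient space. The section $u=u_\emptyset$ has $u|_K=u_K$ for $K\subset J$, and $u|_K=0$ for the other $K\subset T$.
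\end{proof}

\begin{proposition}\label{spectral}
Let $\Fil$ be a transverse filtration of $E$ by subbundles, and let $P$ be a boundary condition such that each $\gr P_J$ is a subbundle of $\Gr_J\gr E$. Then $\gr P$ is a boundary condition. There is a spectral sequence of parabolic Higgs sheaves, with finitely many nonzero differentials, such that
\[
\mathsf E^i_1=F^i(\gr E,\gr P),\qquad \mathsf E^i_\infty=\gr F^i(E,P)
\]
for a transverse filtration of $F^i(E,P)$. Here $i$ is the total degree.
\end{proposition}
\begin{proof}
The hypothesis means that the filtration of $\Gr_JE$ has local splittings compatible with $P_J$. So the $\Fil^qP_J$ are subbundles, and their formation commutes with $\Gr_j$. This gives \eqref{bc} for $\gr P$. Applying Lemma \ref{pieces} to $\Fil^{q+1}P$, $\Fil^qP$ and $\gr^qP$, we see that
\[
0\to L_T(\Fil^{q+1}P)\to L_T(\Fil^qP)\to L_T(\gr^qP)\to0
\]
is exact. Filter the absolute and relative complexes by taking, in step $q$, the $s$-forms with coefficients in $\Fil^{q-s}E$. Their associated gradeds are then the complexes of $(\gr E,\gr P)$. Take the spectral sequence of the relative complex.

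The exact sequence defining the Gauss--Manin operator is strictly filtered, by \eqref{terms}. Its connecting morphism therefore acts on all pages and commutes with the differentials. On $\mathsf E_1$ it is the Gauss--Manin Higgs field of $(\gr E,\gr P)$. On the abutment it lowers the filtration by at most one, and it induces on $\mathsf E_\infty$ the Higgs field of the associated graded.
\end{proof}

\subsection{Passing to the inverse Cartier transform}

Let $k$ have characteristic $p$, and fix a lifting of $f$. Let $E$ be a parabolic Higgs bundle of level $\le\ell<p$, and put $E'=C^{-1}E$. By \eqref{eigen} there is a decomposition
\[
\Gr_JE'=\bigoplus_{K\subset J}\Gr_J^KE',
\]
where $N_j$ is nilpotent on $\Gr^K_JE'$ for $j\in K$ and invertible for $j\in J-K$. Locally $\Gr^K_KE'=\Fr^*\Gr_KE$, with residues $\Fr^*N_j$. If $M\subset\Gr_KE$ is invariant, the sheaves $\Fr^*M$ glue by \eqref{glue} to an invariant subsheaf $C^{-1}M\subset\Gr_K^KE'$. For a boundary condition $P$ define
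\begin{equation}\label{CP}
(C^{-1}P)_J=\bigoplus_{K\subset J}\Big(\Gr^K_JE'\cap\Gr_{J-K}(C^{-1}P_K)\Big).
\end{equation}
The term indexed by $K$ is an invariant direct summand of $\Gr_{J-K}(C^{-1}P_K)$. This is a boundary condition: where $N_j$ is invertible both inclusions in \eqref{bc} are equalities, and where $N_j$ is nilpotent they follow from those for $P$. The construction takes $P^{\log}$ to $P^{\log}$. When the $N_J$ have constant rank it takes $P^{L^2}$ to $P^{L^2}$.

\begin{theorem}\label{cartier}
Suppose $\ell+d<p$. Then $F^i(E,P)$ has level $\le\ell+d$, and there is a natural isomorphism of parabolic sheaves with connection
\[
C^{-1}F^i(E,P)\cong F^i(C^{-1}E,C^{-1}P).
\]
\end{theorem}

As in \cite{DI} and \cite{SZ}, we compare the two sides through a \v Cech complex. The higher homotopies come from integrating over simplices of Frobenius liftings. Extra parameters record the dependence on the lifting chosen on $Y$.

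\begin{proof}
Write $P'=C^{-1}P$, $F=F^i(E,P)$ and $F'=F^i(E',P')$.

\smallskip\noindent\emph{Step 1: a map with parameters.}
Work over an affine open set of $Y$ with a frame $y$ and a standard lifting $\psi$ of Frobenius. Cover its preimage by finitely many affine open sets $U_\alpha$ having adapted frames that extend $y$. On $U_\alpha$ choose a lifting $\phi_\alpha$ with $\tilde f\phi_\alpha=\psi\tilde f$; a standard one will do. Choose also $p$-linear maps $v_{\alpha j}:\Omega^1_X\to\Oo_X$, for $1\le j\le m$, sending $\dlog y_j$ to $1$ and the other $\dlog y_l$ to $0$.

Let $s_1,\dots,s_m$ be coordinates on $\aaaa^m$, and let $\Delta^q=\{\tau_0+\dots+\tau_q=1\}$ be the algebraic simplex. On $U_{\alpha_0\dots\alpha_q}\times\aaaa^m\times\Delta^q$ consider the affine combination
\[
\phi=\sum_{\nu=0}^q\tau_\nu\Big(\phi_{\alpha_\nu}+\sum_js_jv_{\alpha_\nu j}\Big).
\]
Write it as $\phi_{\alpha_0}+h$, and define $\zeta_\phi$ and $\iota_\phi$ by \eqref{zeta} and \eqref{glue}, where $d$ now differentiates $s$ and $\tau$ as well. The result does not depend on the choice of origin $\phi_{\alpha_0}$. Differentiating \eqref{glue} shows that \eqref{conn} still holds. As the forms $\zeta_\phi(\omega)$ are closed, the formula
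\[
\Psi(u\otimes\omega_1\wedge\dots\wedge\omega_l)=\iota_\phi(u)\otimes\zeta_\phi(\omega_1)\wedge\dots\wedge\zeta_\phi(\omega_l)
\]
defines a map from the Higgs complex of $E_b$ to the de Rham complex of $E'_{pb}$ on this product. These maps are compatible with restriction to the faces of $\Delta^q$.

They also respect boundary conditions. Indeed $u|_J\in P_J$ implies $\iota_\phi(u)|_J\in C^{-1}P_J$, and $\zeta_\phi(\dlog t_i)-\dlog t_i$ is the differential of a regular function.

\smallskip\noindent\emph{Step 2: integration.}
By construction
\begin{equation}\label{baseforms}
\zeta_\phi(\dlog y_j)=\dlog y_j+ds_j .
\end{equation}
So in an adapted frame at most $d$ of the forms $\zeta_\phi(\dlog t_i)$ involve $\tau$. Give $\tau_\nu$ and $d\tau_\nu$ degree one. Each of these $d$ forms has degree at most one, and $\iota_\phi$ has degree at most $\ell$. Hence $\Psi$ has degree at most $\ell+d<p$. In this range the integrals
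\[
\int_{\Delta^q}\tau_1^{\gamma_1}\cdots\tau_q^{\gamma_q}\,d\tau_1\cdots d\tau_q=\frac{\gamma!}{(|\gamma|+q)!}
\]
make sense in $k$. Stokes' formula holds too, being an identity over $\zz[1/(p-1)!]$. With the usual signs, the $\int_{\Delta^q}\Psi$ therefore form a map from $\Omega_X(E,P)_b$ to the total \v Cech complex of $\Omega_{X\times\aaaa^m}(E',P')_{pb}$.

By \eqref{baseforms} this map respects the filtrations by forms coming from $Y$ and from $Y\times\aaaa^m$. On the relative complexes it induces $p$-linear maps
\[
\kappa_s:F_a\longrightarrow F'_{pa}[s_1,\dots,s_m],
\]
of degree at most $\ell+d$ in $s$, by the same count as above. Comparing connecting maps and using \eqref{baseforms} gives
\begin{equation}\label{ode}
\nabla\kappa_s(u)=\sum_j\kappa_s(\theta_ju)\dlog y_j,\qquad
\frac{\partial}{\partial s_j}\kappa_s(u)=\kappa_s(\theta_ju),
\end{equation}
where $\theta$ and $\nabla$ are the Gauss--Manin operators. Let $\kappa_\psi$ be the value at $s=0$. It does not depend on the $U_\alpha$ and $\phi_\alpha$, as one sees by taking the union of two systems of choices.

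\smallskip\noindent\emph{Step 3: $\kappa_\psi$ induces an isomorphism $\Fr^*F\to F'$.}
By \eqref{frob} on $Y$, it is enough to show that our map from
\begin{equation}\label{source}
\bigoplus_{c\in\{0,\dots,p-1\}^m}y^c\otimes\Omega_{X/Y}(E,P)_{f^*(a+\dv y^c)/p}
\end{equation}
to the \v Cech resolution of $\Omega_{X/Y}(E',P')_{f^*a}$ is a quasi-isomorphism. This is local on $X$, so we may use a single adapted frame and its standard lifting.

The complex $\Omega_{X/Y}(E',P')_{f^*a}$ is stable under the $\nabla_i$ acting on coefficients. By \eqref{eigen} it is the direct sum of their generalized eigenspaces, indexed by $e$. It is also stable under contraction with $\partial_i$ for $i>m$, and this contraction is a homotopy from $\nabla_i$ to zero. So a summand with $e_i\ne0$ for some $i>m$ is acyclic. On a summand with $e=(c,0)$, the classes in $\Gr_JE'$ lie in $\Gr^J_JE'=\Fr^*\Gr_JE$, and the condition imposed by $P'_J$ is the one imposed by $P_J$. These summands are exactly those of \eqref{source}.

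\smallskip\noindent\emph{Step 4: gluing.}
By \eqref{ode}, the derivative $\partial_s^\gamma\kappa_s(u)$ at $s=0$ is $\kappa_\psi(\theta^\gamma u)$. It vanishes for $|\gamma|>\ell+d$, and $\kappa_\psi$ is injective. So $F$ has level $\le\ell+d$. Since $\kappa_s$ has degree less than $p$, Taylor's formula gives
\[
\kappa_s(u)=\sum_{|\gamma|<p}\frac{s^\gamma}{\gamma!}\,\kappa_\psi(\theta^\gamma u).
\]
Let $\psi+g$ be another standard lifting on $Y$, and put $g_j=g(\dlog y_j)$. The liftings $\phi_\alpha+\sum g_jv_{\alpha j}$ are compatible with $\psi+g$, and the $g_j$ are constant for the relative differential. Hence substituting $s_j=g_j$ in $\kappa_s$ yields $\kappa_{\psi+g}$. The maps $\kappa_\psi$ thus satisfy \eqref{glue}, and by \eqref{ode} they satisfy \eqref{conn}. They glue to a horizontal isomorphism $C^{-1}F\cong F'$.
\end{proof}

\section{Flows}\label{sec-flows}

In this section $k=\Fbar$, a lifting of $(X,D)$ is fixed, and weights are rational. Their denominators may be divisible by $p$.

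\begin{definition}
A \emph{flow} is a sequence $E_0,E_1,\dots$ of parabolic bundles with $\lambda$-connection, in which $E_{\nu+1}$ is either $\gr E_\nu$, for a transverse filtration by subbundles, or $C^{-1}E_\nu$. We require that the sequence, with its filtrations, be eventually periodic, and that $C^{-1}$ occur in the period. The flow has \emph{level $\le\ell$} if $C^{-1}$ is applied only to Higgs bundles of level $\le\ell$. We say that $E_0$ \emph{admits} this flow.
\end{definition}

Along a flow $\ch_j$ is preserved by $\gr$, is multiplied by $p^j$ by $C^{-1}$, and takes finitely many values. So it vanishes for $j>0$.

We use two boundedness theorems on a polarized smooth projective variety.
\begin{enumerate}
\item[(B1)] Reflexive sheaves of fixed rank and fixed numerical $c_1$, with $\mu_{\max}$ bounded above and $\ch_2\cdot H^{n-2}$ bounded below, form a bounded family \cite[Theorem 4.4]{La1}.
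\item[(B2)] The saturated subsheaves of a fixed vector bundle whose degrees are bounded below form a bounded family \cite[Lemma 1.7.9]{HL}.
\end{enumerate}
A bounded family has finitely many members defined over a given finite field. Statement (B2) also holds for parabolic bundles, because a saturated subsheaf $M$ is determined by its level zero piece, whose degree differs from $\deg M$ by a bounded amount.

\subsection{Existence}

Without parabolic structure, the results of this subsection are due to Simpson \cite{Si3}, Lan--Sheng--Zuo \cite{LSZ2} and Langer \cite{La2,La3}. We give proofs that allow arbitrary rational weights. The first uses Simpson's modification of a filtration.

\begin{lemma}\label{simpson}
A torsion free semistable $E$ of degree zero has a transverse filtration by saturated subsheaves such that $\gr E$ is semistable.
\end{lemma}
\begin{proof}
Put $\Theta(\Fil)=\sum_q\deg\Fil^q$; almost all terms are zero. If $\Fil^q=\Fil^{q+1}$, this subsheaf is invariant and has degree $\le0$. Deleting the repetition preserves transversality and does not decrease $\Theta$. So in maximizing $\Theta$ we need only consider filtrations with at most $r-1$ nontrivial terms. Degrees of subsheaves are discrete and bounded above, so the maximum is attained.

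Take a filtration attaining it, and suppose that $M\subset\gr E$ is invariant of positive degree. Passing to leading terms and saturating, we may suppose that $M=\bigoplus M^q$ is graded and saturated. Define a new filtration whose term of index $q+1$ is the preimage of $M^q$ in $\Fil^q$. It is transverse, and it increases $\Theta$ by $\deg M$. This is a contradiction.
\end{proof}

\begin{proposition}\label{existence}
Let $E$ be a semistable parabolic bundle with $\lambda$-connection, of rank $r\le p$, with $c_1(E)$ numerically trivial and $\ch_2(E)H^{n-2}\ge0$. Then $E$ admits a flow of level $\le r-1$. In particular $\ch_2(E)H^{n-2}=0$.
\end{proposition}
\begin{proof}
Work over a finite field of definition, testing semistability on subsheaves defined over it. Let the weights lie in $\frac1N\zz$. Using Lemma \ref{simpson}, put
\[
E_0=E,\qquad E_{2\nu+1}=(\gr E_{2\nu})^{\vee\vee},\qquad E_{2\nu+2}=C^{-1}E_{2\nu+1}.
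\]
All these sheaves are reflexive and semistable, with weights in $\frac1N\zz$ and numerically trivial $c_1$. The odd ones are nilpotent of rank $r$, so have level $\le r-1$. The quotient $T_\nu=E_{2\nu+1}/\gr E_{2\nu}$ is supported in codimension at least two. So $\ch_2\cdot H^{n-2}$ does not decrease at the first kind of step, and it is multiplied by $p^2$ at the second. In particular it stays nonnegative.

\emph{Periodicity.} Let $G$ run through the odd terms and $b$ through $[0,1)^I\cap\frac1N\zz^I$. The $c_1(G_b)$ lie in finitely many numerical classes. Embed $\Omega^1_X$ in a sum of copies of $\Oo(cH)$. A gap larger than $cH^n$ between consecutive Harder--Narasimhan slopes of $G_b$ produces an invariant subsheaf. Semistability therefore bounds $\mu_{\max}(G_b)$. By (B1) the numbers $\ch_2(G_b)H^{n-2}$ are bounded above. By \eqref{ch} their average over $b$ is bounded below, so each is bounded below. By (B1) again there are finitely many $G_b$, and over a finite field there are finitely many maps between them and finitely many Higgs fields. So some $G$ occurs twice. Repeating our choices, we make the sequence eventually periodic. It follows that $\ch_2\cdot H^{n-2}$ vanishes throughout, and that the $T_\nu$ are supported in codimension at least three.

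\emph{Local freeness.} Let $B$ be the union of the supports of the $T_\nu$ and of the loci where some level of some $E_\nu$ is not locally free. Suppose $B$ has a generic point $\eta$, of codimension $c\ge3$. For $2\le j<c$, Lemma \ref{length} gives
\[
\delta_j(E_{2\nu})\le\delta_j(\gr E_{2\nu})=\delta_j(E_{2\nu+1})=p^{-c}\delta_j(E_{2\nu+2}).
\]
By periodicity these numbers vanish. Reflexivity takes care of $j=0,1$. So all levels of all $E_\nu$ are free at $\eta$.

Now fix a level of $E_{2\nu}$, localize at $\eta$, and suppose by descending induction that $\Fil^{q+1}$ is free. The quotient by $\Fil^{q+1}$ has depth at least $c-1\ge2$ and is locally free on the punctured spectrum, so it is reflexive. Its saturated submodule $\gr^q$ is then reflexive, hence a direct summand of the free module $E_{2\nu+1}$. So $\gr^q$ and $\Fil^q$ are free. Thus $T_\nu$ vanishes at $\eta$, a contradiction.

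Hence $B$ is empty, and by Lemma \ref{levelwise} the sequence is a flow.
\end{proof}

\subsection{Subsheaves along the strata}

Let $(E_\nu)$ be a flow, let $J\subset I$, and let $Z$ be a connected component of $D_J$, with any polarization. (On a point all degrees are zero.) Put $V_\nu=\Gr_JE_\nu|_Z$. An invariant subsheaf $M\subset V_0$ has \emph{transforms} $M_\nu\subset V_\nu$, obtained by applying $\gr$ or $C^{-1}$ at each step. They are invariant, and $c_1(M_\nu)=p^{e_\nu}c_1(M)$, where $e_\nu\to\infty$ counts the Cartier steps. The next lemma is a parabolic counterpart of Langer's results on restriction to the boundary \cite{La3}.

\begin{lemma}\label{strata}
Every invariant subsheaf $M\subset V_0$ has degree $\le0$. If $M$ is saturated of degree zero, then:
\begin{enumerate}
\item[(a)] the $M_\nu$ are subbundles and form an eventually periodic sequence;
\item[(b)] for $j\notin J$, the bundle $\Gr_jM$ has degree zero on each component of $Z\cap D_j$.
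\end{enumerate}
In particular $V_0$ is semistable of degree zero.
\end{lemma}
\begin{proof}
The numbers $p^{e_\nu}\deg M$ are degrees of subsheaves of finitely many bundles, so $\deg M\le0$.

(a) The saturation of $M_\nu$ has degree $\le0$, so it has degree zero and agrees with $M_\nu$ in codimension one. All these saturations are defined over one finite field, so by (B2) there are finitely many. Hence $c_1(M)$ is numerically trivial.

Let $s$ be the rank of $M$. To prove that $M$ is a subbundle, it suffices to show that the Pl\"ucker map $\det M\to\bigwedge^sV_0$ vanishes nowhere. Suppose that it vanishes at $z$; then $\dim Z\ge1$. Let $\pi:X'\to X$ be the blow-up of $z$, with boundary $\pi^{-1}(D\cup\{z\})$. This morphism of pairs lifts, by blowing up a lift of $z$ lying on all the $\widetilde D_i$ through $z$. So $(\pi^*E_\nu)$ is a flow. On the strict transform $Z'$ of $Z$ we have $\Gr_J\pi^*E_0=\pi^*V_0$, as one checks on parabolic line bundles. The pulled back Pl\"ucker map vanishes to positive order along the exceptional divisor of $Z'$. Since $\pi^*c_1(M)$ is numerically trivial, the saturated image of $\pi^*M$ has positive degree. This contradicts the first assertion, applied on $X'$.

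So $M$ is a subbundle, and then so is $C^{-1}M$. Consider a step of type $\gr$. The saturation $M'$ of $\gr M$ is a subbundle, by what was just proved. The leading term of the Pl\"ucker map is a nonzero map $\det M\to\det M'$ between parabolic line bundles of degree zero, hence an isomorphism. So the filtration level of the line $\bigwedge^sM(z)$ does not depend on $z$. Up to a constant, this level is the sum over $q$ of the upper semicontinuous functions $\dim(M(z)\cap\Fil^q(z))$. Each of them is therefore constant, and $\gr M=M'$. By induction all $M_\nu$ are subbundles. As there are finitely many, the sequence is eventually periodic.

(b) At a step of type $\gr$ we have $\Gr_jM_{\nu+1}=\gr\Gr_jM_\nu$. At a Cartier step, $C^{-1}\Gr_jM_\nu$ is an invariant direct summand of $\Gr_jM_{\nu+1}$. In the periodic range the ranks must be constant, so this summand is everything, and periodicity forces degree zero. Invariant subsheaves have degree $\le0$, so an invariant direct summand of one of degree zero has degree zero. The assertion follows by descending induction on $\nu$.

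Finally $\deg V_0=0$ follows from (b) by induction on $J$, starting with $M=E_0$.
\end{proof}

\begin{corollary}\label{abelian}
\begin{enumerate}
\item[(a)] A morphism between Higgs bundles that admit flows has constant rank, and its kernel and cokernel admit flows.
\item[(b)] If $E$ admits a flow, each product of residues has constant rank on $\Gr_JE$, and its image has degree zero on each component of $D_J$.
\end{enumerate}
\end{corollary}
\begin{proof}
In both cases we have a map $u:V\to V'$ between semistable objects of degree zero. Its kernel, its image and the saturation $M'$ of its image have degree zero. By Lemma \ref{strata}, $\ker u$ and $M'$ are subbundles. The map $V/\ker u\to M'$ is a generic isomorphism between bundles of equal degree, hence an isomorphism. In case (a), the transforms of $\ker u$ form a flow, and so do the quotients by the transforms of $M'$.
\end{proof}

\section{Proof of the main theorem}\label{sec-proof}

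\subsection{The direct image of a flow}

Keep $k=\Fbar$, and fix a lifting of $f$. Say that a boundary condition has \emph{degree zero} if every $P_J$ has degree zero on every component of $D_J$. If $E$ admits a flow, then $P^{\log}$ and $P^{L^2}$ are boundary conditions of degree zero, by Lemma \ref{strata} and Corollary \ref{abelian}. The following statement involves no bound on the rank.

\begin{theorem}\label{flowimage}
Suppose that $E$ admits a flow of level $\le\ell$, where $\ell+d<p$, and that $P$ has degree zero. Then each $F^i(E,P)$ is a parabolic bundle admitting a flow.
\end{theorem}
\begin{proof}
Let $(E_\nu)$ be the flow. Put $P_0=P$, and let $P_{\nu+1}$ be $\gr P_\nu$ or $C^{-1}P_\nu$ according to the step. These are boundary conditions of degree zero. For $\gr$ this follows from Lemma \ref{strata}(a) and Proposition \ref{spectral}. For $C^{-1}$ it follows from \eqref{CP} and Lemma \ref{strata}(b). By (B2) the sequence $(E_\nu,P_\nu)$ is eventually periodic.

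Put $G^i_\nu=F^i(E_\nu,P_\nu)$. At a Cartier step $G^i_{\nu+1}=C^{-1}G^i_\nu$, by Theorem \ref{cartier}. At any other step there is a spectral sequence with $\mathsf E^i_1=G^i_{\nu+1}$ and $\mathsf E^i_\infty=\gr G^i_\nu$.

\smallskip\noindent\emph{The periodic range.}
Here we use a version of the length argument familiar from Fontaine modules \cite{Fa,OV}. The generic rank of $G^i_\nu$ is nondecreasing in $\nu$, hence constant. So all differentials vanish generically, and they vanish wherever the levels of the $G^i_\nu$ are all locally free.

Suppose that the locus where one of these levels is not locally free has a generic point $\eta$, of codimension $c\ge1$. At $\eta$, each level of $\mathsf E_\infty$ is a quotient of a submodule of $\mathsf E_1$ by a module of finite length. Hence
\[
\delta_0(G^i_\nu)\le\delta_0(\mathsf E^i_\infty)\le\delta_0(G^i_{\nu+1}).
\]
A Cartier step multiplies $\delta_0$ by $p^c$. By periodicity $\delta_0$ vanishes. The images of the differentials have finite length at $\eta$, so they are zero there, by induction on the page. Thus $G^i_{\nu+1}=\gr G^i_\nu$ at $\eta$, which gives $\delta_j(G^i_\nu)\le\delta_j(G^i_{\nu+1})$ for all $j<c$. By periodicity these numbers vanish too. Lemma \ref{length} now contradicts the choice of $\eta$.

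So in the periodic range the $G^i_\nu$ are parabolic bundles, and the spectral sequences degenerate. The weights are rational: at the generic point of $Q_j$ a jump can occur only when some $m_{ij}a_j$ with $m_{ij}\neq0$ is a weight of $E_\nu$. Hence these $G^i_\nu$ form a flow.

\smallskip\noindent\emph{Descending induction.}
Suppose that the $G^i_{\nu+1}$ are bundles admitting flows, for all $i$. At a Cartier step $G^i_\nu$ is a bundle by \eqref{frob}, and we place it in front of the flow of $G^i_{\nu+1}$. At any other step, Corollary \ref{abelian}(a) shows page by page that all terms of the spectral sequence are bundles admitting flows. So $\gr G^i_\nu$ is a bundle admitting a flow. Then $G^i_\nu$ is a bundle filtered by subbundles, and we place it in front of that flow. Eventually we reach $\nu=0$.
\end{proof}

Combining this with Proposition \ref{existence}, where $\ell=r-1$, and with Lemma \ref{strata} on $Y$, we obtain parts 1 and 3 of Theorem \ref{main} over $\Fbar$ for rational weights. The assertion on residues is Corollary \ref{abelian}(b).

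\subsection{Arbitrary ground fields}

Let $k$ be arbitrary, the weights still being rational. Choose a finitely generated subring $R\subset k$ over which the data, and a given polarization of $Y$, are defined. In characteristic zero take $R$ smooth over $\zz$ with $(r+d)!$ invertible. Every homomorphism $R\to\Fbar$ then lifts to $W_2(\Fbar)$, and $p>r+d$. In characteristic $p$ arrange that $\tilde f$ is defined over $W_2(R)$, which is possible because $W_2(k)$ is the union of such rings. In both cases a closed point of $\operatorname{Spec}R$ gives a lifted morphism over $\Fbar$.

After localizing $R$, these specializations satisfy the hypotheses of the theorem. For semistability this is the usual Quot scheme argument \cite[Proposition 2.3.1]{HL}, invariance being a closed condition. Up to twist, only finitely many coherent sheaves occur among the cokernels of the products of residues, the terms of the complexes, and the direct images. By generic flatness we may assume that they are flat over $R$ and commute with specialization.

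The conclusions now pass from one closed fiber to the geometric generic fiber. Local freeness does so by flatness and properness. With Lemma \ref{levelwise} this gives part 1 and the assertion on residues. An invariant subsheaf of positive degree would specialize to one, and so would a cycle having nonzero intersection with some $\ch_j$. This gives part 3.

The same specialization, applied to Proposition \ref{existence}, yields Bogomolov's inequality. Under our assumptions on $k$ and $r$, a semistable $E$ with rational weights and numerically trivial $c_1$ satisfies
\begin{equation}\label{bog}
\ch_2(E)H^{n-2}\le0 .
\end{equation}

\subsection{Real weights}

Let $\Lambda\subset\rr$ be a finite dimensional $\qq$-subspace containing $1$ and the weights of $E$. Let $A$ be the real affine space of $\qq$-linear maps $\rho:\Lambda\to\rr$ with $\rho(1)=1$, and let $\rho_0\in A$ be the inclusion. For $\rho$ near $\rho_0$, replacing each weight $w$ by $\rho(w)$ preserves the order of the weights and defines a parabolic bundle $E^\rho$.

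For a saturated subsheaf $M$ we have $\deg M^\rho=\rho(\deg M)$, and the numbers $\deg M$ lie in finitely many cosets of $\zz$. So $E^\rho$ is semistable for $\rho$ near $\rho_0$. By linearity $c_1(E^\rho)$ is numerically trivial. The function
\[
q(\rho)=\ch_2(E^\rho)H^{n-2}
\]
is a rational polynomial on $A$ of degree at most two. By \eqref{bog} and the density of rational points, $q\le0$ near $\rho_0$. Since $q(\rho_0)=0$, the partial derivatives of $q$ in rational coordinates vanish at $\rho_0$. But a rational affine function on $A$ is evaluation at an element of $\Lambda$, so it vanishes at $\rho_0$ only if it is zero. Hence $q$ is identically zero. The case already proved therefore applies to $E^\rho$ for all rational $\rho$ near $\rho_0$.

The assertion on residues is unaffected by relabeling weights. Given a level $a$, choose $\Lambda$ to contain its coordinates. Then $F^i(E)_a=F^i(E^\rho)_{\rho(a)}$ for $\rho$ close enough to $\rho_0$, so this sheaf is locally free. Lemma \ref{levelwise} gives part 1. Comparing jumps at the generic points of $Q$, we get $F^i(E)^\rho=F^i(E^\rho)$ for rational $\rho$ near $\rho_0$. Part 3 follows on letting $\rho$ tend to $\rho_0$.

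\subsection{End of the proof}

The differentials of $\Omega_{X/Y}(E,P)$ are $\Oo_Y$-linear, and all its higher direct images are locally free. The projection formula gives the first statement of part 2. By Kato's structure theorem \cite[Theorem 3.5]{Ka}, $f$ is \'etale locally a monomial map, in which the horizontal coordinates do not appear. So if $f$ is flat, the horizontal strata $D_J$ are flat over $Y$. By Lemma \ref{pieces} the terms of the complex are then flat over $Y$, which gives the second statement.

A nilpotent Higgs bundle of rank $r$ has level $\le r-1$, so part 4 is Theorem \ref{cartier}. This completes the proof of Theorem \ref{main}.\qed

\section{Examples and complements}\label{sec-further}

\subsection{Optimality of the bound}

The examples rest on the behavior of tensor products of Jordan blocks in characteristic $p$. The same phenomenon limits Serre's theorem on tensor products of semisimple representations \cite{Se}.

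\begin{theorem}\label{sharp}
Let $k$ have characteristic $p$, and let $r,d\ge1$ with $r+d>p$. There exist a log smooth morphism $f$ of relative dimension $d$ onto a curve, with no horizontal divisor and liftable to $W(k)$, and a semistable Higgs bundle $E$ of rank $r$, with trivial parabolic structure and vanishing Chern classes, such that $F^d(E)$ has an invariant subsheaf of positive degree.

For $d=1$ and $r=2p$ there is also such an $E$ for which $F^1(E)_0$ is not locally free.
\end{theorem}
\begin{proof}
Let $Y$ be a connected modular curve of full level $N\ge3$ prime to $p$, let $Q$ be its cusps, and let $S\to Y$ be the universal generalized elliptic curve \cite{DR}. This is a semistable family defined over $W(k)$. The first direct image of $(\Oo_S,0)$ is $U=L\oplus L^{-1}$, where $\deg L>0$. Its Higgs field is the Kodaira--Spencer isomorphism $L\cong L^{-1}\otimes\Omega^1_Y$ \cite[Section 10.13]{KM}.

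Let $f:X\to Y$ be a projective toroidal resolution, performed over $W(k)$, of the $d$-th fiber power of $S$. It is log smooth. For $d=1$ take $X=S$. Put
\[
G_r=L^{r-1}\oplus L^{r-3}\oplus\dots\oplus L^{1-r},
\]
with the Higgs field that maps each summand isomorphically to the next one tensored with $\Omega^1_Y$. The saturated invariant subsheaves of $f^*G_r$ are the sums of final summands. So $E=f^*G_r$ is semistable for any polarization, and its Chern classes vanish. Adding trivial summands to the example of rank $p$ handles $r>p$, so assume $r\le p$.

Cup product gives a map of Higgs sheaves $G_r\otimes U^{\otimes d}\to F^d(E)_0$, injective by the K\"unneth formula over $Y-Q$. Locally the Higgs field $\theta$ of the source is a sum of commuting operators whose $p$-th powers vanish. So $\theta^p=0$. The top summand of the source is $L^w$, with $w=r-1+d\ge p$. It generates an invariant subbundle
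\[
M=L^w\oplus L^{w-2}\oplus\dots\oplus L^{w-2(q-1)}
\]
for some $1\le q\le p$. Its degree is $q(w-q+1)\deg L>0$.

For the last assertion take $d=1$ and $G=G_p$. Then $q=w=p$, so $M=G\otimes L\subset G\otimes U$. Since $L^2\cong\Omega^1_Y$, Riemann--Roch gives $\chi(L)=\frac12\deg Q>0$. So $L$ has a nonzero section, and this section has zeros. It defines a Higgs morphism $u:G\to G\otimes U$ whose cokernel has torsion.

Put $B=\mathcal End(G)$. The Leray spectral sequence for Higgs complexes gives an exact sequence
\[
{\mathbb H}^1(f^*B\otimes\Omega^\bullet_S)\to\operatorname{Hom}_{\rm Higgs}(G,G\otimes U)\to{\mathbb H}^2(B\otimes\Omega^\bullet_Y)\to{\mathbb H}^2(f^*B\otimes\Omega^\bullet_S).
\]
The last map is injective, because $f$ has a section. So $u$ is the connecting map $F^0(f^*G)_0\to F^1(f^*G)_0$ of some Higgs extension $E$ of $f^*G$ by $f^*G$. This $E$ is semistable of rank $2p$ with vanishing Chern classes, and $F^1(E)_0$ contains the cokernel of $u$.
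\end{proof}

Thus, in positive relative dimension, $r+d\le p$ is the exact range of Theorem \ref{main}. We have not determined the exact range for local freeness alone. For families of curves it holds when $r<p$ and can fail when $r\ge2p$.

The lifting hypothesis is needed as well. For Moret-Bailly's pencil of abelian surfaces over ${\mathbb P}^1$ \cite{MB}, the sheaf $R^1f_*\Oo_X\cong\Oo(1)\oplus\Oo(-p)$ is killed by the Higgs field. So part 3 fails there with $r=1$ and $d=2$.

\subsection{The complex analytic case}\label{sec-analytic}

Let $k=\cc$, and let $\Delta$ now be a disc around $0$ with coordinate $\lambda$. By a \emph{twistor family} on $(X,D)$ we mean a holomorphic parabolic bundle on $X\times\Delta$ with a relative $\lambda$-connection, whose residue on each graded piece of weight $b$ is $-\lambda b$ plus a nilpotent operator. The complexes of Section \ref{sec-setup} are defined in the same way for such families.

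\begin{proposition}\label{twistor}
Let $f$ be flat and log smooth. Let $\mathscr E$ be a twistor family whose member $E$ at $\lambda=0$ satisfies the hypotheses of Theorem \ref{main}, and suppose that the generic ranks of the $N_J$ do not depend on $\lambda$. Suppose given, for every $i$, a twistor family $\mathscr G^i$ on $(Y,Q)$ and a horizontal isomorphism $F^i(\mathscr E)\cong\mathscr G^i$ over $(Y-Q)\times\Delta$. Then $F^i(E)\cong\mathscr G^i|_{\lambda=0}$ as parabolic Higgs bundles on $Y$.
\end{proposition}
\begin{proof}
By Theorem \ref{main}, $N_J$ attains its generic rank at every point of $D_J\times\{0\}$. It therefore has constant rank after shrinking $\Delta$. By Lemma \ref{pieces} the relative complex is then flat over $Y\times\Delta$ and restricts to that of $E$. The dimensions of its cohomology on the fibers are constant on $(Y-Q)\times\Delta$ by hypothesis, and on $Y\times\{0\}$ by the theorem. By semicontinuity they are constant everywhere, after shrinking $\Delta$ again. So $\mathscr F=F^i(\mathscr E)$ is a parabolic bundle that restricts to $F^i(E)$.

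Work near a general point of $Q_j$. Filter the quotient of the complexes at levels $a$ and $a-\epsilon$ by lowering the level along one component $D_l$ at a time. The resulting piece has weight $m_{lj}a$ along $D_l$. On $D_l$, the normal Euler field divided by $m_{lj}$ lifts the Euler field of $Q_j$. By Cartan's homotopy formula, the Gauss--Manin residue on the direct image of this piece is induced by $\operatorname{res}_{D_l}(\nabla)/m_{lj}$, whose only eigenvalue is $-\lambda a$. Hence $\mathscr F$ is a twistor family.

For $\lambda\ne0$, both $\mathscr F_a$ and $\mathscr G^i_a$ are therefore Deligne's extension of $\lambda^{-1}\nabla$ with residue eigenvalues in $[-a_j,1-a_j)$. The given isomorphism extends outside a subset of codimension two, and so everywhere by Hartogs' theorem.
\end{proof}

For a harmonic bundle as in \cite{DPS}, the twistor families and the constancy of the ranks come from \cite{Mo2}. The isomorphism over $Y-Q$ is the theory of Zucker and Sabbah for the smooth fibers \cite{Zu}, \cite[Section 6.2]{Sa}. With Remark \ref{rem-dps}, the proposition then gives the identification in part 4 of \cite[Theorem 3.6]{DPS}, without any computation of $V$-filtrations at the nodes.

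\end{document}
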